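\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand\eps{\varepsilon}
\newcommand\T{\mathbb T}
\newcommand\R{\mathbb R}
\newcommand\E{\mathbf E}
\newcommand\PP{\mathbf P}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cC{\mathcal C}
\newcommand\fs{\mathfrak s}
\newcommand\avg{\operatorname{avg}}
\newcommand\dv{\operatorname{div}}
\renewcommand\phi{\varphi}

\title{A Sharp Phase Transition in the Weakly Coupled\\ Four-Dimensional Anderson Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

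\begin{document}
\maketitle

\begin{abstract}
Let $\xi_\eps$ be white noise on the four-dimensional torus, mollified at scale $\eps$, and let $H=-\Delta-\lambda|\log\eps|^{-1/2}\xi_\eps$. We prove that the bottom of the spectrum undergoes a phase transition at $\lambda_c=2\pi/\sqrt3$, independently of the mollifier. For every $\lambda<\lambda_c$, the renormalized eigenvalues converge to those of $(1-\lambda^2/2\pi^2)^{1/4}(1-\Delta)$, and the resolvent has Gaussian fluctuations with an explicit variance. For $\lambda>\lambda_c$, the ground state collapses, and no renormalization keeps its energy bounded. The transition occurs strictly before the effective variance diverges. The proof uses localization, Gaussian suprema and the sharp Sobolev inequality, and no Feynman diagrams.
\end{abstract}

\section{Introduction}

\subsection{The AH in the Critical Dimension}

Let $\xi$ be white noise on $\T=\R^4/\mathbb Z^4$. Fix a smooth radial probability density $\rho$ supported in the unit ball, and put $\rho_\eps=\eps^{-4}\rho(\cdot/\eps)$ and $\xi_\eps=\rho_\eps*\xi$. For $\lambda>0$, the weakly coupled Anderson Hamiltonian (AH) is
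\begin{equation}
H=-\Delta-g\,\xi_\eps,\qquad g=\frac{\lambda}{\sqrt\ell},\qquad \ell=\log\frac1\eps .
\end{equation}
We denote its eigenvalues by $E_1\le E_2\le\cdots$. In four dimensions white noise scales like the Laplacian. All length scales between $\eps$ and $1$ then contribute comparably, which dictates the size of $g$. Three questions arise as $\eps\to0$.

\begin{problem}[Stability]\label{p1}
For which $\lambda$ is $E_1-c_\eps$ tight for some constants $c_\eps$?
\end{problem}
\begin{problem}[Eigenvalues]\label{p2}
For such $\lambda$, find the limit of $E_k-c_\eps$.
\end{problem}
\begin{problem}[Fluctuations]\label{p3}
For such $\lambda$, find the fluctuations of $(H-c_\eps)^{-1}$.
\end{problem}

\subsection{AH with White Noise}

In dimensions two and three, the AH with white noise is constructed by paracontrolled calculus or regularity structures \cite{AC,La}. Up to dimension three, its extreme eigenvalues on large boxes are governed by a Gagliardo--Nirenberg--Sobolev constant \cite{Ch,CvZ,HL}. Gaudreau Lamarre \cite{GL} showed that this constant can be reached by elementary means if the mollification scale is tied to the volume. One localizes to small boxes, treats the quadratic form on each box as a Gaussian process, and compares its upper tail with the number of boxes. That paper also treats $d\ge4$ at fixed coupling, where it finds no transition. It does not consider weak coupling.

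The construction methods above do not apply in dimension four. Gabriel and Rosati \cite{GR} study the weakly coupled model through its renormalized perturbation series, and find Gaussian fluctuations of the Green function. A preprint of Deng and Shen \cite{DS}, which we cite from memory, proves Gaussian fluctuations for sufficiently small $\lambda$ by a high-order diagrammatic expansion. To our knowledge, the answer to Problem \ref{p1} was not known, and Problems \ref{p2} and \ref{p3} had not been solved nonperturbatively beyond small $\lambda$.

\subsection{Main Results}

\begin{definition}[Critical Coupling]
Let $S=8\pi/\sqrt6$ be the best constant in the Sobolev inequality $S\|\psi\|_4^2\le\|\nabla\psi\|_2^2$ on $\R^4$ \cite{Ta}. Put
\[\lambda_c=S/\sqrt8=2\pi/\sqrt3 .\]
We call $\lambda<\lambda_c$ the stable phase and $\lambda>\lambda_c$ the collapsed phase.
\end{definition}

\subsubsection{Stable Phase}

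\begin{definition}[Renormalization]
Let $\Pi$ be the orthogonal projection onto constant functions. Let $c_\eps$ be the median of $\inf\operatorname{spec}(H-\Pi)$, and put $A=H-c_\eps$.
\end{definition}

\begin{theorem}[Stable Phase]\label{main1}
Let $\lambda<\lambda_c$ and $\eps\to0$.
\begin{enumerate}
\item There is $\delta>0$ such that, with probability tending to one, $\langle\psi,A\psi\rangle\ge\delta\|\psi\|_4^2$ for all $\psi\in H^1(\T)$.
\item Let $0=\mu_1<\mu_2\le\cdots$ be the eigenvalues of $-\Delta$ on $\T$. For every $k$,
\[E_k-c_\eps\to\Big(1-\frac{\lambda^2}{2\pi^2}\Big)^{1/4}(1+\mu_k)\qquad\text{in probability}.\]
\item Let $\zeta$ be smooth and real, $\phi=(1-\Delta)^{-1}\zeta$, and $G=\langle\zeta,A^{-1}\zeta\rangle$. Then $G\to\langle\zeta,\phi\rangle$ in probability, and
\[\frac{G-\operatorname{Med}G}{g}\to N\Big(0,\ \Big(1-\frac{\lambda^2}{2\pi^2}\Big)^{-1}\int_\T\phi^4\Big)\qquad\text{in distribution}.\]
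\end{enumerate}
\end{theorem}

\subsubsection{Collapsed Phase}

\begin{definition}[Variational Constant]
Let
\[\Lambda(\lambda)=\sup\big\{\sqrt8\,\lambda\|\rho*\phi^2\|_2-\|\nabla\phi\|_2^2:\ \phi\in C_c^\infty(\R^4),\ \|\phi\|_2=1\big\}.\]
\end{definition}

\begin{theorem}[Collapsed Phase]\label{main2}
Let $\lambda>\lambda_c$. Then $\Lambda(\lambda)>0$ and $\eps^2E_1\to-\Lambda(\lambda)$ in probability. No constants $c_\eps'$ make $E_1-c'_\eps$ tight. Moreover, for some $c>0$, the $L^2$-normalized ground state satisfies $\|\psi_1\|_4\ge\eps^{-c}$ with probability tending to one.
\end{theorem}

\begin{remark}
In the stable phase, (1) and (2) show that $\|\psi_1\|_4$ stays bounded. Thus $\lambda_c$ is also the localization threshold for the ground state.
\end{remark}

\begin{remark}
The variance in Theorem \ref{main1} has a pole at $\lambda=\sqrt2\,\pi$, the critical value suggested by perturbation theory. Since $\lambda_c<\sqrt2\,\pi$, the spectrum collapses before the pole is reached.
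\end{remark}

\begin{remark}
We do not treat $\lambda=\lambda_c$, and we do not identify $c_\eps$ with a sum of diagrams. Theorem \ref{main2} does not exclude Gaussian fluctuations of the resolvent for $\lambda_c<\lambda<\sqrt2\,\pi$ at energies far above $E_1$.
\end{remark}

\subsection{Related Methods}

The localization argument of \cite{GL}, which builds on \cite{Ch}, is applied here at every scale at once. We combine it with the concentration-compactness principle of Lions \cite{Li}, the truncation estimates of Stampacchia \cite{St}, and the landscape function of Filoche and Mayboroda \cite{FM}. Variance inequalities in homogenization are used as in \cite{GO}. Scale-by-scale homogenization has been applied to critical random drifts in \cite{ABK,CMOW}, and the second-order computation in Section \ref{s5} is the one behind the Landau--Lifshitz--Matheron formula. The central limit theorem uses the Malliavin--Stein identity \cite{NP}.

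\subsection{Organization}

Section \ref{s2} explains the strategy, and Section \ref{s3} fixes notation. Sections \ref{s4}--\ref{s6} analyze $A$ under an a priori assumption. Section \ref{s7} removes that assumption and proves Theorem \ref{main1}. Section \ref{s8} proves Theorem \ref{main2}. The Gaussian facts (G1)--(G4) that we use are stated in the appendix.

\section{Proof Strategy}\label{s2}

This section is heuristic and is not used in the proofs.

\subsection{Stability Reduces to Gaussian Suprema}

If $\|\psi\|_4=1$, then $\langle\psi,A\psi\rangle$ is Gaussian with variance at most $g^2$. Hence the infimum of the form over any family of such functions is $g$-Lipschitz in the noise. At scale $s=\eps^{1-\tau}$ there are $s^{-4}$ boxes, so the worst box falls below a typical one by at most
\[g\sqrt{8\log(1/s)}=\lambda\sqrt{8(1-\tau)}.\]
At $\tau=0$ the typical infimum is $S$. This gives the threshold $\sqrt8\lambda=S$.

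\subsection{Scaling Heuristics}

At larger scales, the typical infimum is changed by all the smaller scales. Writing $\psi=hf$ with $h=A^{-1}1$ turns $A$ into a divergence-form operator with weight $h^2$. Let $V$ be the variance accumulated by $\log h$ below scale $s$. The effective conductivity is $e^V$, while the mean of $h^4$ is $e^{8V}$. The typical Sobolev constant is therefore $Se^{-3V}$. We compute $e^{-4V}=1-\lambda^2\tau/2\pi^2$, and find that $Se^{-3V}>\lambda\sqrt{8(1-\tau)}$ for all $\tau$ when $\lambda<\lambda_c$.

These computations require a Sobolev inequality for $A$ with some positive constant. They return one whose constant does not depend on the one assumed. Continuity in $\lambda$ then closes the argument.

\section{Setup and Notation}\label{s3}

\subsection{Basic Notation}

We write $q(\psi)=\langle\psi,A\psi\rangle$, and $\avg_B$ for the average over $B$. Fix a smooth radial probability density $\eta$ supported in $B(0,1/8)$, and put $\eta_t=t^{-4}\eta(\cdot/t)$. If $\sum_i\chi_i^2=1$, the IMS formula reads
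\begin{equation}\label{ims}
q(\psi)=\sum_iq(\chi_i\psi)-\int\psi^2\sum_i|\nabla\chi_i|^2 .
\end{equation}
The derivative of $F$ with respect to $\xi$ is $DF\in L^2(\T)$, and ``Lipschitz'' refers to $L^2$ shifts of $\xi$. For $a\in[0,1]$ let $\xi^a=a\xi+\sqrt{1-a^2}\,\xi'$, where $\xi'$ is an independent copy of $\xi$. A superscript $a$ marks an object built from $\xi^a$.

\subsection{The A Priori Assumption}

Let $\fs=\inf\{q(\psi):\|\psi\|_4=1\}$. Since $\|Dq(\psi)\|_2\le g\|\psi\|_4^2$, the variable $\fs$ is concave and $g$-Lipschitz. The same holds for the infimum over any deterministic subfamily. For $\lambda=0$ we have $A=1-\Delta$, and we denote the corresponding value by $\fs_0\in(0,1]$.

\begin{assumption}\label{ass}
The numbers $\delta\in(0,1)$ and $\lambda_1<\lambda_c$ are fixed, $\eps\to0$ along a sequence, $\lambda=\lambda_\eps\in(0,\lambda_1]$, and $\E\fs\ge2\delta$.
\end{assumption}

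This assumption is in force until the end of Proposition \ref{improve}, and constants may depend on $\delta$. For $C_0$ large, (G1) and a union bound show that the convex set
\[\cG=\{\fs\ge\delta,\ \|g\xi_\eps\|_\infty\le C_0\eps^{-2}\}\]
has probability tending to one. In particular $|c_\eps|\le C\eps^{-2}$.

Let $\E_*$ denote expectation conditional on $\xi\in\cG$ and $\xi^a\in\cG$. This is a convex condition on $(\xi,\xi')$, so (G2) applies. The conditional law is invariant under translations, coordinate permutations and coordinate reflections.

For a random variable $Y$, we write $Y=O(b)$ if $\E_*|Y|^p\le C_pb^p$ for every $p\geq1$. We write $Y=o(1)$ if all these moments tend to zero. Such bounds are uniform in $a$, in the points and in the scales involved.

\subsection{Landscape Functions}

For $r\in[\eps,1]$ define, on $\cG$,
\[A_r=A+r^{-2}-1,\quad h_r=r^{-2}A_r^{-1}1,\quad w_r=h_r^2,\quad u_r=\log h_r,\quad X_r=\|u_r\|_\infty .\]
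We omit the index when $r=1$. Since $A_r\ge\delta$, its inverse is positivity improving, so $h_r>0$. Integration by parts gives
\begin{equation}\label{gs}
\cE_r(f):=\int w_r|\nabla f|^2+r^{-2}\int h_rf^2=\langle h_rf,A_rh_rf\rangle\ge\delta\|h_rf\|_4^2 .
\end{equation}

\section{A Priori Estimates}\label{s4}

\begin{lemma}\label{basic}
On $\cG$ we have $\delta\int h\le\int h_r\le1/\delta$, $\|\nabla u_r\|_\infty\le C/\eps$ and $X_r\le C\ell$. Moreover $\int h=1+o(1)$.
\end{lemma}
\begin{proof}
The first claim follows from the spectral theorem, since $\delta/x\le r^{-2}/(x+r^{-2}-1)\le1/\delta$ for $x\ge\delta$.

The potential of $A_r$ is bounded by $C\eps^{-2}$, so comparison with a constant gives $h_r\ge c\eps^2r^{-2}$. Hence $|\Delta h_r|\le C\eps^{-2}h_r$. The Harnack and gradient estimates at scale $\eps$ give $|\nabla h_r|\le Ch_r/\eps$ and $h_r\le C\eps^{-4}\int h_r$.

Finally, $\|D\int h\|_2\le g\|h\|_4^2\le g/\delta^2$, so $\int h$ is within $O(g)$ of its mean. On $\cG$, the inequality $\int h=\langle1,A^{-1}1\rangle\le1$ is equivalent to $A-\Pi\ge0$. The constant Fourier mode of $\xi$ shifts the spectrum by an independent Gaussian, so $A-\Pi\ge0$ has probability exactly $1/2$. The mean is therefore $1+o(1)$.
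\end{proof}

\subsection{Green Functions}

For a source $\nu$, let $f=h_r^{-1}A_r^{-1}(\nu/h_r)$. Then
\begin{equation}\label{green}
-\dv(w_r\nabla f)+r^{-2}h_rf=\nu,\qquad D\int\nu u_r=g\,\rho_\eps*(w_rf).
\end{equation}

\begin{lemma}\label{gl}
Let $0<t\le r$, and let $\nu\ge0$ satisfy $\|\nu\|_1\le1$ and $\|\nu\|_{4/3}\le C/t$. On $\cG$, for every $y>0$,
\begin{equation}\label{levels}
\int_{f\le y}w_r^2f^2\le C\big(1+X_r+\log_+(yr^2)\big),\qquad
\int_{f>y}w_r^2f^2\le C\Big(1+X_r+\log_+\frac1{yt^2}\Big).
\end{equation}
If also $\nu$ is supported in $B(0,\sigma/2)$ with $\sigma\le1/4$, and $B=B(0,\sigma)$, then
\begin{equation}\label{far}
\int_Bw_rf^{3/2}\le C\sigma\,\Xi,\qquad\int_{B^c}w_r^2f^3\le C\sigma^{-2}\Xi^2,\qquad
\Xi=\avg_Bw_r+(\avg_Bw_r^{-5})^{1/7}.
\end{equation}
\end{lemma}
\begin{proof}
Testing \eqref{green} with $f\wedge y$ gives $\cE_r(f\wedge y)\le y$. By \eqref{gs},
\begin{equation}\label{weak}
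\int_{f>y}w_r^2\le(\delta y)^{-2}.
\end{equation}
So each dyadic range of values of $f$ contributes at most $C$ to $\int w_r^2f^2$. Testing with $1$ gives $\int h_rf\le r^2$, so $\int_{f\le y}w_r^2f^2\le ye^{3X_r}r^2$. Testing with $f$ gives $\|h_rf\|_4\le Ce^{X_r}/t$, so $\int_{f>y}w_r^2f^2\le Ce^{4X_r}t^{-4}y^{-2}$. These three bounds prove \eqref{levels}.

For \eqref{far}, the set $\{f\le\sigma^{-2}\}$ contributes at most $C\sigma\avg_Bw_r$ to the first integral. By H\"older's inequality and \eqref{weak}, its complement contributes at most
\[\Big(\int_{f>\sigma^{-2}}w_r^2f^{7/4}\Big)^{6/7}\Big(\int_Bw_r^{-5}\Big)^{1/7}\le C\sigma(\avg_Bw_r^{-5})^{1/7}.\]
Next, let $\chi$ vanish on $B(0,\sigma/2)$ and equal one on $B^c$, with $|\nabla\chi|\le C/\sigma$. Testing with $\chi^2f^{1/2}$ and using Young's inequality gives $\cE_r(\chi f^{3/4})\le C\sigma^{-2}\int_Bw_rf^{3/2}$. Now apply \eqref{gs}.
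\end{proof}

For signed $\nu$, apply the lemma to the positive and negative parts. By duality, for $t\le\min(r,1/4)$ and $\|k\|_2=1$,
\begin{equation}\label{sens}
\big(\avg_{B(x,t)}|\langle Du_r(\cdot),k\rangle|^4\big)^{1/4}\le Cg\big(1+X_r+\log(r/t)\big)^{1/2}.
\end{equation}

\subsection{Moments and Separation of Scales}

\begin{lemma}\label{scales}
For every real $p$ we have $h_r(x)^p=O(1)$, and $X_r=O(\sqrt\ell)$. Moreover:
\begin{enumerate}
\item For $t\le r$, $\ \eta_t*u_r(x)-\E_*u_r=O\big((g^2\log(r/t)+\ell^{-1/2})^{1/2}\big)$.
\item If $v=u_R-u_r$ with $r\le R\le1$, and $|x-y|/r\to0$, then $v(x)-v(y)=o(1)$.
\item For $\eps/\ell\le t\le t'\le1$ and $|x-y|\le Ct'$,
\[\eta_t*u(x)-\eta_{t'}*u(y)=O\big((g^2\log(t'/t))^{1/2}\big)+o(1).\]
\item For $s\in[\eps,1]$, $\ u-\eta_s*u=u_s-\E_*u_s+o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F_r=\eta_{\eps/\ell}*u_r(0)$. By Lemma \ref{basic}, $|F_r-u_r(0)|\le C/\ell$. By \eqref{green}, \eqref{levels} and $X_r\le C\ell$,
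\begin{equation}\label{lip}
\|DF_r\|_2\le C\qquad\text{on }\cG .
\end{equation}
So $F_r-\E_*F_r$ is uniformly sub-Gaussian by (G2). Lemma \ref{basic} and stationarity give $c\le\E_*h_r(0)\le C$, hence $|\E_*F_r|\le C$. This proves the moment bounds. A union bound over an $\eps$-net gives $X_r=O(\sqrt\ell)$. Claim (1) now follows from (G2) and \eqref{levels}.

For (2), the equations for $h_r$ and $h_R$ give
\[\int w_r|\nabla v|^2=\int\Big(h_rAh_r-w_r\frac{Ah_R}{h_R}\Big)\le r^{-2}\int h_r\le Cr^{-2}.\]
By stationarity and Cauchy--Schwarz, $\E_*|\nabla v(0)|\le C/r$. Interpolate this with the bounded moments of $v$.

For (3), replace $u$ by $u_r$ with $r=\min(1,\ell t')$, at a cost $o(1)$ by (2). Then apply (1) to both terms, noting that $g^2\log\ell\to0$.

For (4), use (3), (2) and (1) in turn. Up to $o(1)$, they show that $u-\eta_s*u$ equals $u-\eta_{s/\ell}*u$, then $u_s-\eta_{s/\ell}*u_s$, then $u_s-\E_*u_s$.
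\end{proof}

In particular, (2) and (3) give
\begin{equation}\label{micro}
u_r(x)-u_r(y)=o(1)\qquad\text{for }|x-y|\le\eps\text{ and }r\ge\ell\eps .
\end{equation}
Define
\[V(s)=\operatorname{Var}_*u_s(0),\qquad K(a,s)=\operatorname{Cov}_*\big(u_s(0),u_s^a(0)\big).\]
These quantities are bounded. By (3) and (4), they change by $o(1)$ when $s$ is multiplied by a bounded factor. Since $\PP(\cG)\to1$, the dependence of $V$ on $a$ through the conditioning is $o(1)$, and $V(s)=K(1,s)+o(1)$.

\section{Homogenization}\label{s5}

Consider scales $\eps\le s\le r\le1$ of one of two kinds.
\begin{itemize}
\item $s\to0$ and $s/r\to0$. In this case put $\Omega=\R^4$.
\item $s=r=1$. In this case put $\Omega=\T$.
\end{itemize}
Write $V=V(s)$ and $K=K(a,s)$, and set
\[\kappa=\eta_s*u_r(0),\qquad\omega(y)=u_r(sy)-\kappa,\qquad W=e^{2\omega-V}.\]

\begin{proposition}\label{hom}
The following hold in probability.
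\begin{enumerate}
\item For $\chi\in C_c(\Omega)$ and real $p,p'$,
\[\int\chi\,e^{p\omega+p'\omega^a}-e^{(p^2+p'^2)V/2+pp'K}\int\chi\to0 .\]
\item For $\phi\in C_c^\infty(\Omega)$ there are a random smooth function $\tilde\phi$ and a random smooth vector field $j$ with the following properties. Both $\tilde\phi-\phi$ and $j$ are supported in $\operatorname{supp}\nabla\phi$, $\dv j=\Delta\phi$, and
\[\|\tilde\phi-\phi\|_8\to0,\qquad\int W^{-1}|j|^2\to\int|\nabla\phi|^2,\qquad\int W^{-1}|W\nabla\tilde\phi-j|^2\to0 .\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix an integer $n$. We prove both statements up to errors $O(n^{-1/2})+o(1)$, where $o(1)$ refers to $\eps\to0$ with $n$ fixed. Letting $n\to\infty$ slowly then gives the result.

\emph{Step 1. Bands.} Let $t_k=\eps(s/\eps)^{k/n}$ for $0\le k\le n$. If $t_1/t_0\le\ell^2$, put $\theta_k=0$ for all $k$. Otherwise let $N_k$ be the decaying radial solution of
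\[\Delta N_k=\eta_{t_{k-1}}-\eta_{t_k/\ell^2},\qquad1\le k\le n,\]
and put $\theta_k=N_k*u$. By Newton's theorem, $N_k$ is supported in $B(0,t_k/8\ell^2)$. Also $\|\nabla N_k\|_1\le Ct_k/\ell^2$.

Put $U_k=\Delta\theta_k$. By stationarity and the Calder\'on--Zygmund inequality, the moments of $\nabla^{m+2}\theta_k$ are controlled by those of $\nabla^mU_k$. Lemma \ref{scales} thus gives, with constants independent of $n$,
\begin{equation}\label{bands}
\nabla\theta_k=O(t_k\ell^{-2}),\qquad\nabla^{m+2}\theta_k=O(t_{k-1}^{-m}),\qquad\nabla^2\theta_k=O(n^{-1/2})+o(1).
\end{equation}
It also gives, locally uniformly in $y$,
\[\omega(y)=\sum_kU_k(sy)+o(1),\qquad\sum_kU_k=u_s-\E_*u_s+o(1).\]
All exponential moments of $\omega$ and $U_k$ are bounded, by Jensen's inequality. Stationarity gives $\E_*U_k=0$ and $\E_*|\nabla^2\theta_k|^2=\E_*U_k^2$. For $k<i$ it gives $\E_*U_kU_i=-\E_*\nabla\theta_k\cdot\nabla U_i=O(\ell^{-2})$, and likewise when one or both factors are built from $\xi^a$. Therefore
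\begin{equation}\label{sumvar}
\sum_k\E_*(pU_k+p'U_k^a)^2=(p^2+p'^2)V+2pp'K+o(1).
\end{equation}

\emph{Step 2. Averaging.} Let $Y=F(\nabla^2\theta_k,\nabla^2\theta_k^a)$, where $F$ is a polynomial times the exponential of a linear combination of the two traces. We claim that
\begin{equation}\label{lln}
\eta_{t_k/\ell}*Y=\E_*Y+o(1).
\end{equation}
By Lemma \ref{scales}(2) and the Calder\'on--Zygmund inequality, replacing $u$ by $u_{t_k}$ in $\theta_k$ changes $Y$ by $o(1)$. Make this replacement, and let $B=B(0,t_k/\ell)$.

Convolution with $\nabla^2N_k$ is uniformly bounded on $L^4$, and $N_k$ has support much smaller than $B$. By H\"older's inequality and \eqref{sens}, the derivative of $\eta_{t_k/\ell}*Y(0)$ with respect to the noise has norm at most
\[C\big(\avg_B|\nabla F|^{4/3}\big)^{3/4}\,g\big(1+X_{t_k}+X^a_{t_k}+\log\ell\big)^{1/2}=o(1).\]
Now (G2) proves \eqref{lln}.

Suppose that a field $Z$ is supported in a ball of radius $Cs$, with $Z=O(1)$ and $\nabla Z=O(1/t_k)$. Then $Z=\eta_{t_k/\ell}*Z+O(1/\ell)$, and \eqref{lln} gives
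\begin{equation}\label{peel}
s^{-4}\int YZ=(\E_*Y)\,s^{-4}\int Z+o(1).
\end{equation}

\emph{Step 3. Proof of (1).} We may take $\chi$ smooth. Apply \eqref{peel} for $k=1,\dots,n$ in turn, with $Y=e^{pU_k+p'U_k^a}$. The field $Z$ consists of $\chi(\cdot/s)$ and the factors with larger index. By \eqref{bands},
\[\E_*Y=1+\tfrac12\E_*(pU_k+p'U_k^a)^2+O(n^{-3/2})+o(1).\]
The claim follows from \eqref{sumvar}.

\emph{Step 4. Proof of (2).} Put $\phi_n=s\phi(\cdot/s)$ and $j_n=\nabla\phi_n$. Define, for $k=n,\dots,1$,
\[\phi_{k-1}=\phi_k-2\nabla\theta_k\cdot\nabla\phi_k,\qquad
j_{k-1}=j_k+2\sum_b\partial_b\big(j_k\,\partial_b\theta_k-(j_k)_b\nabla\theta_k\big).\]
The correction to $j_k$ is the divergence of an antisymmetric tensor, so $\dv j_{k-1}=\dv j_k$. All corrections are supported in $\operatorname{supp}\nabla\phi_n$. By \eqref{bands} and induction, $\nabla^{m+1}\phi_k$ and $\nabla^mj_k$ are $O(t_k^{-m})$, with constants depending on $n$. Hence $\phi_0-\phi_n=O(s\ell^{-2})$, and
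\[\nabla\phi_{k-1}=(I-2\nabla^2\theta_k)\nabla\phi_k+o(1),\qquad
j_{k-1}=(I+2U_kI-2\nabla^2\theta_k)j_k+o(1).\]
The expectations of the matrices $e^{2U_k}(I-2\nabla^2\theta_k)^2$ and $e^{-2U_k}(I+2U_kI-2\nabla^2\theta_k)^2$ are multiples of $I$, by cubic symmetry. Taking normalized traces, the multiples are, up to $O(n^{-3/2})+o(1)$,
\begin{align*}
\E_*e^{2U_k}\big(1-U_k+|\nabla^2\theta_k|^2\big)&=1+\E_*U_k^2,\\
\E_*e^{-2U_k}\big(1+3U_k+2U_k^2+|\nabla^2\theta_k|^2\big)&=1-\E_*U_k^2 .
\end{align*}
Set $\tilde\phi=s^{-1}\phi_0(s\,\cdot)$ and $j=j_0(s\,\cdot)$. Applying \eqref{peel} for $k=1,\dots,n$ and using \eqref{sumvar}, we obtain
\[\int e^{\pm2\omega}|Z_\pm|^2=e^{\pm V}\int|\nabla\phi|^2+O(n^{-1/2})+o(1),\qquad Z_+=\nabla\tilde\phi,\quad Z_-=j .\]
Also $\int j\cdot\nabla\tilde\phi=-\int\tilde\phi\,\Delta\phi=\int|\nabla\phi|^2+o(1)$. Expanding $\int W^{-1}|W\nabla\tilde\phi-j|^2$ finishes the proof.
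\end{proof}

\begin{remark}\label{use}
Choose a countable dense family of test functions and exponents. There are events of probability tending to one such that Proposition \ref{hom} holds along any sequence of samples from them. We argue deterministically along such sequences, passing to subsequences on which $V$ converges. Along them, $e^{p\omega}$ converges weakly to $e^{p^2V/2}$ in $L^m_{\rm loc}$ for every finite $m$.

By H\"older's inequality, a bound on $\int W|\nabla f_\eps|^2$ gives a local bound on $\nabla f_\eps$ in $L^{3/2}$. Together with a local $L^1$ bound, this gives compactness in $L^{11/5}_{\rm loc}$. Suppose that $f_\eps\to f$, and that the $f_\eps$ are periodic or have a common compact support. Then $-\int f\Delta\phi=\lim\int j\cdot\nabla f_\eps$, and Cauchy--Schwarz gives
\begin{equation}\label{lsc}
\int|\nabla f|^2\le\liminf\int W|\nabla f_\eps|^2 .
\end{equation}

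In the case $s=r=1$, Lemma \ref{basic} gives $e^{\kappa+V/2}\to1$. Hence $W/w\to1$, $h\rightharpoonup1$ and $w\rightharpoonup e^V$.
\end{remark}

\section{Flow of the Variance}\label{s6}

Let $f$ solve \eqref{green} with $\nu=\eta_{\eps/\ell}$, so that $DF_r=g\,\rho_\eps*(w_rf)$. Let $G_0(y)=1/(4\pi^2|y|^2)$.

\begin{lemma}\label{greenlim}
Let $\ell\eps\le s\le r/\ell$, and put $\tilde f(y)=s^2e^{2\kappa+V}f(sy)$. For every compact $Q\subset\R^4\setminus\{0\}$, $\|W\tilde f-WG_0\|_{L^2(Q)}=o(1)$.
\end{lemma}
\begin{proof}
By \eqref{far} and Lemma \ref{scales}, $\int_{|y|>\sigma}W^2\tilde f^3=O(1)$ for each fixed $\sigma>0$. Hence $\|W\tilde f\|_{L^{5/2}(Q)}=O(1)$, and it suffices to show that $\tilde f\to G_0$ in measure on $Q$, in probability. Since $\kappa$ is tight, we may restrict to samples on which it is bounded.

The function $\tilde f$ solves $-\dv(W\nabla\tilde f)+e=\tilde\nu$. Here $\tilde\nu$ is a probability density whose support shrinks to $0$, and $e(y)=s^4r^{-2}(h_rf)(sy)$. By \eqref{far}, H\"older's inequality and $s/r\to0$, we have $e\to0$ in $L^1_{\rm loc}(\R^4)$ and in $L^2_{\rm loc}(\R^4\setminus\{0\})$. The Caccioppoli inequality bounds $\int W|\nabla\tilde f|^2$ on compact subsets of $\R^4\setminus\{0\}$. So, along a subsequence, $\tilde f\to\bar f\ge0$ in $L^2_{\rm loc}(\R^4\setminus\{0\})$. Moreover $\bar f\in L^3(\{|y|>1\})$.

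Let $\phi\in C_c^\infty(\R^4)$ be constant near $0$, and test the equation with $\tilde\phi$. Proposition \ref{hom}(2) gives
\[\phi(0)=\lim\int W\nabla\tilde f\cdot\nabla\tilde\phi=\lim\int j\cdot\nabla\tilde f=-\int\bar f\,\Delta\phi .\]
Thus $\bar f$ is nonnegative and harmonic off the origin, with unit flux. By B\^ocher's theorem and Liouville's theorem, $\bar f-G_0$ is constant. Integrability at infinity forces the constant to vanish.
\end{proof}

\begin{proposition}\label{flow}
Let $y(\tau)=1-(1-\lambda^2\tau/2\pi^2)^{1/2}$. Uniformly in $a,\tau\in[0,1]$,
\[K(a,\eps^{1-\tau})=-\tfrac12\log\big(1-ay(\tau)\big)+o(1).\]
In particular, $e^{-4V(\eps^{1-\tau})}=1-\lambda^2\tau/2\pi^2+o(1)$.
\end{proposition}
\begin{proof}
By \eqref{lip}, $F_r$ has a $C$-Lipschitz extension from $\cG$. Since $\PP(\cG)\to1$, (G3) gives
\begin{equation}\label{cov}
K(a,r)=g^2\int_0^a\E_*\big\langle\rho_\eps*(w_rf),\rho_\eps*(w_r^bf^b)\big\rangle\,db+o(1),
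\end{equation}
where the conditioning inside the integral uses $b$.

We first discard the regions $|x|\le4\ell\eps$ and $|x|\ge r/4\ell$. On the first, split according to whether $f\le(\ell\eps)^{-2}$, and use \eqref{levels} on the upper part. On the second, split according to whether $f\le(\ell/r)^2$, and use \eqref{levels} on the lower part and \eqref{far} on the upper part. In both regions $\int w_r^2f^2=O(\sqrt\ell)$. After multiplication by $g^2$ this is $o(1)$.

Cover the remaining region by dyadic annuli $\{s<|x|<2s\}$. By Lemma \ref{greenlim} and \eqref{micro}, the contribution of one annulus to the inner product is
\[\int_{1<|y|<2}WW^bG_0^2+o(1)=\frac{\log2}{8\pi^2}\,e^{2V(s)+4K(b,s)}+o(1),\]
where the equality is Proposition \ref{hom}(1). There are at most $C\ell$ annuli. Writing $k(a,\tau)=K(a,\eps^{1-\tau})$, we obtain
\[k(a,\tau)=\frac{\lambda^2}{8\pi^2}\int_0^\tau\!\!\int_0^ae^{2k(1,\tau')+4k(b,\tau')}\,db\,d\tau'+o(1).\]
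The function $-\frac12\log(1-ay(\tau))$ solves this equation exactly, because $(1-y)y'=\lambda^2/4\pi^2$. It is bounded, as $\lambda_1^2<2\pi^2$, and so is $k$. Gr\"onwall's inequality concludes the proof.
\end{proof}

\section{Stable Phase}\label{s7}

\subsection{Localization Bounds}

Fix $\gamma,\varrho\in(0,1)$. For $s\in[\eps,1/4]$, let $\cC(x,s)$ be the set of $\psi\in H^1(\T)$ that are supported in $B(x,s)$ and satisfy
\[\|\psi\|_4=1,\qquad\int_{B(z,\varrho s)}\psi^4\le\gamma\quad\text{for all }z.\]
For $s=1$, use the same definition without the support condition. Let $T(x,s)=\inf_{\cC(x,s)}q$.

\begin{lemma}\label{typical}
Let $s\to0$ and $S'=S$, or let $s=1$ and $S'=\fs_0$. With probability tending to one,
\[T(0,s)\ge S'e^{-3V(s)}-C\gamma^{1/8},\]
where $C$ does not depend on $\varrho$.
\end{lemma}
\begin{proof}
We use Remark \ref{use} with $r=1$. Let $\psi_\eps\in\cC(0,s)$ satisfy $q(\psi_\eps)\le S$. We may assume $\psi_\eps\ge0$. Write $s\psi_\eps(sy)=e^{\omega(y)}f_\eps(y)$. By \eqref{gs}, $q(\psi_\eps)\ge e^V\int W|\nabla f_\eps|^2$. When $s=1$ there is an additional term $e^{-\kappa}\int e^\omega f_\eps^2$.

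Pass to a subsequence with $f_\eps\to f$. When $s=1$, the additional term converges to $e^V\int f^2$. In both cases \eqref{lsc} gives
\begin{equation}\label{en}
\liminf q(\psi_\eps)\ge e^VS'\|f\|_4^2 .
\end{equation}

For fixed $L$, we have $\|e^\omega(f_\eps\wedge L)\|_4\to e^{2V}\|f\wedge L\|_4$. Let $z=e^\omega(f_\eps-L)_+$, and view $q$ in the rescaled coordinates. Then $q(z)\le S$ by \eqref{gs}, and $\|z\|_2^2\le|\{f_\eps>L\}|^{1/2}\le CL^{-1/2}$.

Take $\sum\chi_i^2=1$ with bounded overlap and supports in balls of radius $\varrho$. Using $\fs\ge\delta$ and \eqref{ims},
\[\|z\|_4^4\le C\sum_i\|\chi_iz\|_4^4\le C\gamma^{1/2}\sum_iq(\chi_iz)\le C\gamma^{1/2}\big(S+\varrho^{-2}L^{-1/2}\big).\]
Letting $L\to\infty$ gives $1\le e^{2V}\|f\|_4+C\gamma^{1/8}$. Combine this with \eqref{en}.
\end{proof}

\begin{lemma}\label{loc}
For each small $\gamma$ there is $\varrho=\varrho(\gamma,\delta)$ such that, on $\cG\cap\{\fs\le1\}$,
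\[\min T(x,s)\le\fs+C\gamma .\]
The minimum is over $(x,s)=(0,1)$ and the pairs with $s=2^i\eps\le1/4$, $i\ge0$, and $x$ in a fixed grid of mesh at most $s/8$ with $O(s^{-4})$ points.
\end{lemma}
\begin{proof}
Take $\|\psi\|_4=1$ with $q(\psi)\le\fs+\delta\gamma/8$. Let $t$ be the smallest radius for which some ball $B(x,t)$ has $\psi^4$-mass $\gamma/2$. Let $m$ be a large integer. If $2^mt>1/32$, then $\psi\in\cC(0,1)$ for $\varrho=2^{-m-5}$, and we are done.

Otherwise, one of the $m$ dyadic annuli around $x$ between the radii $t$ and $2^mt$ has mass at most $1/m$. Take $\chi_1^2+\chi_2^2=1$, varying only on that annulus, with $\chi_1=1$ inside it and $\chi_1=0$ outside it. In four dimensions $\|\nabla\chi_i\|_4\le C$, so the error in \eqref{ims} is at most $Cm^{-1/2}$.

Put $m_i=\|\chi_i\psi\|_4^4$. Then $m_1\ge\gamma/2$, $m_1+m_2\ge1-1/m$, and
\[\fs+\delta\gamma/8\ge\fs\big(\sqrt{m_1}+\sqrt{m_2}\big)-Cm^{-1/2}.\]
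If $m_2\ge\gamma/2$, then $(\sqrt{m_1}+\sqrt{m_2})^2\ge1+\gamma-1/m$. This is a contradiction once $m=m(\gamma,\delta)$ is large. Hence $m_1\ge1-\gamma$.

The function $\psi'=\chi_1\psi/\|\chi_1\psi\|_4$ is supported in $B(x,2^mt)$. It has mass at most $\gamma$ in every ball of radius $t$, and $q(\psi')\le\fs+C\gamma$. The potential is bounded by $C\eps^{-2}$, so $q(\psi')\ge S-C(2^mt/\eps)^2$. This forces $2^mt\ge c\eps$. Therefore $\psi'$ belongs to one of the listed classes, with $s$ comparable to $2^mt$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}(1)}

Let $\delta_0=\min\{\fs_0/3,\ S(1-\lambda_1^2/\lambda_c^2)/2\}$. This number does not depend on $\delta$.

\begin{proposition}\label{improve}
Under Assumption \ref{ass}, $\liminf\E\fs\ge\delta_0$.
\end{proposition}
\begin{proof}
Each $T(x,s)$ is $g$-Lipschitz, and its law does not depend on $x$. Write $s=\eps^{1-\tau}$. There are $O(s^{-4})$ centers at each of $O(\ell)$ scales. By (G1), with probability tending to one, all pairs in Lemma \ref{loc} satisfy
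\begin{align*}
T(x,s)&\ge\operatorname{Med}T(0,s)-g\sqrt{8\log(1/s)+4\log\ell}\\
&\ge\operatorname{Med}T(0,s)-\lambda\sqrt{8(1-\tau)}-o(1).
\end{align*}
Put $\beta=\lambda^2/\lambda_c^2$, so that $\sqrt8\lambda=S\sqrt\beta$. By Proposition \ref{flow} and Bernoulli's inequality,
\[e^{-3V(s)}=\big(1-\tfrac23\beta\tau\big)^{3/4}+o(1)\ge\sqrt{1-\beta\tau}-o(1).\]
For $s\le1/\ell$, Lemma \ref{typical} therefore gives, up to an error $C\gamma^{1/8}+o(1)$,
\[T(x,s)\ge S\big(\sqrt{1-\beta\tau}-\sqrt{\beta-\beta\tau}\big)\ge S(1-\beta)/2 .\]

For $s>1/\ell$ we have $\tau\to1$, so the deviation term is $o(1)$. Along sequences with $s\to0$, Lemma \ref{typical} applies directly. If $s$ stays bounded below, then $\cC(0,s)$ is contained in the class $\cC(0,1)$ with a smaller $\varrho$. In either case $T(x,s)\ge\fs_0e^{-3V(1)}\ge\fs_0/3$, up to the same error.

Lemma \ref{loc} and $\gamma\to0$ show that $\PP(\fs\ge\delta_0-\gamma')\to1$ for every $\gamma'>0$. Since $\fs$ is $g$-Lipschitz, the claim follows.
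\end{proof}

We now remove Assumption \ref{ass}. Fix $\eps$. For $\lambda>0$, the constant Fourier mode gives $\inf\operatorname{spec}(H-\Pi)$ a positive density, so its median is unique. At $\lambda=0$ this variable is deterministic. It follows that $c_\eps$ is continuous in $\lambda\ge0$. So is $\E\fs$, because a change of potential moves $\fs$ by at most the $L^2$ norm of that change. At $\lambda=0$ we have $\E\fs=\fs_0$.

Take $\delta=\delta_0/4$. Suppose that, for arbitrarily small $\eps$, some $\lambda\le\lambda_1$ had $\E\fs<2\delta$. The intermediate value theorem would then give $\lambda_\eps\in(0,\lambda_1]$ with $\E\fs=2\delta$. This contradicts Proposition \ref{improve}.

Hence Assumption \ref{ass} holds for every fixed $\lambda\le\lambda_1$, and (1) follows from (G1). \qed

\subsection{Proof of Theorem \ref{main1}(2)}

We use Remark \ref{use} with $s=r=1$. By \eqref{gs}, the numbers $E_k-c_\eps$ are the min-max values of $\cE(f)/\int wf^2$.

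Let $\phi_1,\dots,\phi_k$ be orthonormal Laplace eigenfunctions for $\mu_1,\dots,\mu_k$. Proposition \ref{hom} gives
\[\cE(\tilde\phi_i,\tilde\phi_m)\to(1+\mu_i)\mathbf 1_{i=m},\qquad\int w\tilde\phi_i\tilde\phi_m\to e^V\mathbf 1_{i=m}.\]
Hence $\limsup(E_k-c_\eps)\le e^{-V}(1+\mu_k)$.

Conversely, the first $k$ normalized eigenfunctions of the quotient have bounded energy. Along a subsequence they converge in $L^{11/5}$ to orthogonal functions of squared norm $e^{-V}$. Applying \eqref{lsc} on their span gives the matching lower bound. Proposition \ref{flow} identifies $e^{-V}$. \qed

\subsection{Proof of Theorem \ref{main1}(3)}

Put $\psi=A^{-1}\zeta=hf$. For any $z$ with $\cE(z)\le1$, we have $\cE(f,z)=\int h\zeta z$. Proposition \ref{hom}(2) gives $\cE(\tilde\phi,z)=\int(-\Delta\phi+h\phi)z+o(1)$, uniformly in such $z$. Thus
\[\cE(f-\tilde\phi,z)=\int(1-h)(\Delta\phi)\,z+o(1).\]
These $z$ lie in a fixed compact subset of $L^2$, and $h\rightharpoonup1$. So $\cE(f-\tilde\phi)\to0$. By \eqref{gs},
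\[\|\psi-h\phi\|_4\to0\qquad\text{in probability}.\]
In particular, $G\to\langle\zeta,\phi\rangle$.

On $\cG$ we have $DG=g\,\rho_\eps*\psi^2$, whose norm is at most $Cg$. Let $\bar G$ be a $Cg$-Lipschitz extension of $G$, and put $Z=(\bar G-\E\bar G)/g$. By \eqref{micro} and Proposition \ref{hom}(1), for each $a$ and in probability,
\[\langle DZ(\xi),DZ(\xi^a)\rangle=\int ww^a\phi^4+o(1)=e^{2V(1)+4K(a,1)}\int\phi^4+o(1).\]
The left side is bounded. With $y=y(1)$, Proposition \ref{flow} shows that $\int_0^1\langle DZ(\xi),DZ(\xi^a)\rangle\,da$ converges in $L^1$ to
\[\sigma^2=\int_0^1\frac{da}{(1-y)(1-ay)^2}\int\phi^4=\frac1{(1-y)^2}\int\phi^4=\Big(1-\frac{\lambda^2}{2\pi^2}\Big)^{-1}\int\phi^4 .\]
By (G3), the characteristic function $\chi$ of $Z$ satisfies $\chi'(t)=-\sigma^2t\chi(t)+o(1)$, locally uniformly in $t$. Therefore $Z\to N(0,\sigma^2)$. Since $G=\bar G$ with probability tending to one, and the limit has median zero, (3) follows. \qed

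\section{Collapsed Phase}\label{s8}

We now prove Theorem \ref{main2}. The first two steps follow the scheme of \cite{GL}. Rescale space by $\eps$. Then $\eps^2H$ becomes $-\Delta-g\,\rho*\xi$ on a torus of side $1/\eps$, where $\xi$ again denotes a white noise.

\subsection{Lower Bound for $-\eps^2E_1$}

Fix a compactly supported $\phi$ with $\|\phi\|_2=1$. It has $c\eps^{-4}$ translates for which the variables $\langle\rho*\xi,\phi^2\rangle$ are independent Gaussians of variance $\|\rho*\phi^2\|_2^2$. Their maximum is $(1+o(1))\sqrt{8\ell}\,\|\rho*\phi^2\|_2$ in probability. Hence $-\eps^2E_1\ge\Lambda(\lambda)-o(1)$.

Choose $\phi$ with $\sqrt8\lambda\|\phi\|_4^2>\|\nabla\phi\|_2^2$, which is possible because $\sqrt8\lambda>S$. Dilating $\phi$ preserves the ratio of the two sides and makes $\|\rho*\phi^2\|_2/\|\phi\|_4^2$ tend to one. So $\Lambda(\lambda)>0$.

\subsection{Upper Bound for $-\eps^2E_1$}

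For a ball of fixed radius $R$, consider the supremum of $\langle\rho*\xi,\phi^2\rangle/\|\rho*\phi^2\|_2$ over nonzero $\phi$ supported in the ball. It is $1$-Lipschitz. Its mean is at most $C_R$, because $\|\rho*\phi^2\|_2\ge c_R\|\phi\|_2^2$.

By (G1), the maximum of these suprema over a covering by $C\eps^{-4}$ balls is at most $(1+o(1))\sqrt{8\ell}$ in probability. The IMS formula now gives $-\eps^2E_1\le\Lambda(\lambda)+C/R^2+o(1)$. Let $R\to\infty$.

\subsection{Fluctuations and the Ground State}

We return to the unit torus and write $\Lambda=\Lambda(\lambda)$. Call a cube of side comparable to $\eps$ bad if $g\xi_\eps>\Lambda\eps^{-2}/2$ somewhere in it. By (G1), a cube is bad with probability at most $\eps^{c_1}$, for some $c_1\in(0,1)$.

With probability tending to one, the bad cubes of a fixed tiling have total volume at most $\eps^{c_1/2}$, and $g\xi_\eps\le C\eps^{-2}$ everywhere. Since $\int g\xi_\eps\psi_1^2\ge-E_1$, the bad cubes carry a positive fraction of $\int\psi_1^2$. By Cauchy--Schwarz, $\|\psi_1\|_4^4\ge c\eps^{-c_1/2}$.

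The field $\xi_\eps$ has nonnegative covariance. By (G4), the probability that no cube is bad is at least $\exp(-C\eps^{-4+c_1})$. On that event $-E_1\le\Lambda\eps^{-2}/2$.

Let $Q(x)$ be the quantile of $-E_1$ at level $\Phi(x)$, where $\Phi$ is the standard normal distribution function. We have shown that $Q(-x_0)\le\Lambda\eps^{-2}/2$ for $x_0=C\eps^{-2+c_1/2}$. Also $Q(0)\ge3\Lambda\eps^{-2}/4$. Since $-E_1$ is convex in $\xi$, the function $Q$ is convex by (G4). Hence
\[Q(1)-Q(0)\ge\frac{Q(0)-Q(-x_0)}{x_0}\ge c\,\eps^{-c_1/2}\to\infty .\]
So no centering of $E_1$ is tight. \qed

\appendix
\section{Appendix: Gaussian Inequalities}

\begin{itemize}
\item[(G1)] If $F$ is $L$-Lipschitz, then $\PP(\pm(F-\operatorname{Med}F)>t)\le e^{-t^2/2L^2}$ and $|\E F-\operatorname{Med}F|\le L$; see \cite{Bo}.

\item[(G2)] A Gaussian measure conditioned on a convex set of positive measure satisfies the Gaussian logarithmic Sobolev inequality with the same constant \cite{FU}. Consequently \cite{AS}, under the conditional measure and for $p\ge2$,
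\[\E_*|F-\E_*F|^p\le C_p\E_*\|DF\|_2^p,\qquad\E_*e^{F-\E_*F}\le e^{\sup\|DF\|_2^2/2}.\]

\item[(G3)] A function that is $L$-Lipschitz on a set of positive measure has an $L$-Lipschitz extension, whose derivative agrees with the original one almost everywhere on that set \cite{Bo}. For Lipschitz $F_1,F_2$,
\[\operatorname{Cov}\big(F_1(\xi),F_2(\xi^a)\big)=\int_0^a\E\langle DF_1(\xi),DF_2(\xi^b)\rangle\,db ;\]
see \cite{NP}.

\item[(G4)] If $F$ is convex, then $t\mapsto\Phi^{-1}(\PP(F\le t))$ is concave \cite{Eh}. Decreasing events of a Gaussian field with nonnegative covariance are positively correlated \cite{Pi}.
\end{itemize}

\begin{thebibliography}{99}\small
\bibitem{AS} S. Aida, D. Stroock. Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities. Math. Res. Lett. 1 (1994).
\bibitem{AC} R. Allez, K. Chouk. The continuous Anderson hamiltonian in dimension two. arXiv:1511.02718.
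\bibitem{ABK} S. Armstrong, A. Bou-Rabee, T. Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. Preprint (2024).
\bibitem{Bo} V. I. Bogachev. Gaussian Measures. AMS (1998).
\bibitem{CMOW} G. Chatzigeorgiou, P. Morfe, F. Otto, L. Wang. The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off. Preprint (2022).
\bibitem{Ch} X. Chen. Quenched asymptotics for Brownian motion in generalized Gaussian potential. Ann. Probab. 42 (2014).
\bibitem{CvZ} K. Chouk, W. van Zuijlen. Asymptotics of the eigenvalues of the Anderson Hamiltonian with white noise potential in two dimensions. arXiv:1907.01352.
\bibitem{DS} Y. Deng, H. Shen. The four-dimensional Anderson model: a case study for critical SPDEs. Preprint (cited from memory).
\bibitem{Eh} A. Ehrhard. Sym\'etrisation dans l'espace de Gauss. Math. Scand. 53 (1983).
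\bibitem{FU} D. Feyel, A. S. \"Ust\"unel. The notion of convexity and concavity on Wiener space. J. Funct. Anal. 176 (2000).
\bibitem{FM} M. Filoche, S. Mayboroda. Universal mechanism for Anderson and weak localization. Proc. Natl. Acad. Sci. USA 109 (2012).
\bibitem{GR} S. Gabriel, T. Rosati. Fluctuations in the weakly coupled 4D Anderson Hamiltonian. arXiv:2602.22509.
\bibitem{GL} P. Y. Gaudreau Lamarre. Phase transitions in asymptotically singular Anderson Hamiltonian and parabolic model. arXiv:2008.08116.
\bibitem{GO} A. Gloria, F. Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. Ann. Probab. 39 (2011).
\bibitem{HL} Y.-S. Hsu, C. Labb\'e. Asymptotic of the smallest eigenvalues of the continuous Anderson Hamiltonian in $d\le3$. Stoch. PDE Anal. Comput. 11 (2023).
\bibitem{La} C. Labb\'e. The continuous Anderson hamiltonian in $d\le3$. arXiv:1809.03718.
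\bibitem{Li} P.-L. Lions. The concentration-compactness principle in the calculus of variations. The limit case, part 1. Rev. Mat. Iberoam. 1 (1985).
\bibitem{NP} I. Nourdin, G. Peccati. Normal Approximations with Malliavin Calculus. Cambridge University Press (2012).
\bibitem{Pi} L. D. Pitt. Positively correlated normal variables are associated. Ann. Probab. 10 (1982).
\bibitem{St} G. Stampacchia. Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus. Ann. Inst. Fourier 15 (1965).
\bibitem{Ta} G. Talenti. Best constant in Sobolev inequality. Ann. Mat. Pura Appl. 110 (1976).
\end{thebibliography}

\end{document}
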